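\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\I}{{\mathcal I}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\kk}{{\mathbf k}}
\newcommand{\pp}{{\mathbf p}}
\newcommand{\vac}{{\mathsf v}}
\newcommand{\an}{{\mathsf a}}
\newcommand{\ww}{{\mathfrak w}}
\newcommand{\Hgev}{\mathcal H_{2g+2,q}}
\newcommand{\Hodd}{\mathcal H_{2g+1,q}}
\newcommand{\USp}{\operatorname{USp}}
\newcommand{\spc}{\operatorname{sp}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\Var}{\operatorname{Var}}
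\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\ave}[1]{\left\langle#1\right\rangle}
\newcommand{\op}[1]{\left\|#1\right\|_{\mathrm{op}}}
\newcommand{\sumd}{\sideset{}{^*}\sum}

\begin{document}

\title[Zeros of hyperelliptic zeta functions, uniformly in the genus]
{Counting zeros of hyperelliptic zeta functions, uniformly in the genus and the interval}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compare the number of zeros in an interval, for the zeta function of a random hyperelliptic curve of genus $g$ over $\FF_q$, with the number of eigenangles of a random matrix in $\USp(2g)$. We show that the total variation distance between the two counts is $O(q^{-1/150})$, uniformly in the genus and the interval, and jointly for any fixed number of intervals. Intervals on the scale of the mean spacing are allowed. For one interval, the distribution functions differ by $O(q^{-1/150})$ times the Gaussian density, up to the scale of large deviations. This bound is best possible apart from the exponent. For every fixed odd $q$ we obtain the central limit theorem of Faifman and Rudnick with the optimal error term and range.
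\end{abstract}

\maketitle

\section{Introduction}

Let $q$ be an odd prime power and let $g\geq1$. A monic square-free polynomial $Q\in\FF_q[x]$ of degree $2g+2$ determines a smooth projective curve of genus $g$ with affine model $y^2=Q(x)$. By Weil's theorem, its zeta function is
$$\frac{\det(I-u\sqrt q\,\Theta_Q)}{(1-u)(1-qu)}$$
for a conjugacy class $\Theta_Q$ in $\USp(2g)$. We write $\Hgev$ for the set of these $Q$, with the uniform probability measure.

A matrix $U\in\USp(2g)$ has eigenvalues $e^{\pm2\pi i\theta_j}$, where $0\leq\theta_j\leq\frac12$ and $1\leq j\leq g$. For $\I=[-\frac\beta2,\frac\beta2]$ with $0<\beta<1$, let $N_\I$ be the number of the $2g$ angles $\pm\theta_j$ that lie in $\I$. It is an even integer. Put
$$S_\I=N_\I-2g\beta,\qquad \sigma^2=\frac2{\pi^2}\log\bigl(2+2g\beta(1-\beta)\bigr).$$
We want to compare the distribution of $N_\I$ when $U=\Theta_Q$ with its distribution under Haar measure.

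Two limit theorems are known. Katz and Sarnak \cite{KS} proved that for fixed $g$ the first distribution tends to the second as $q\to\infty$. Effective forms of the underlying equidistribution theorem \cite{FLX,KU} save a power of $q$, but the exponent tends to zero as the group grows. Faifman and Rudnick \cite{FR} fixed $q$ instead. They proved that $S_\I$ has variance asymptotic to $\sigma^2$ and that $S_\I/\sigma$ is asymptotically a standard Gaussian, when $g\beta\to\infty$ and $\beta$ is fixed or tends to zero. Their theorem does not determine the probability of an individual value of $N_\I$. It also leaves out the local regime $\beta\asymp1/g$, which they pose as a problem and which is the subject of a conjecture of Katz and Sarnak \cite{KS-BAMS}.

Work on the local regime has concerned smooth statistics with restricted Fourier support, usually in the companion family of degree $2g+1$; see \cite{Rudnick,ERR}. The homological stability theorems of Bergstr\"om, Diaconu, Petersen and Westerland \cite{BDPW} and of Miller, Patzt, Petersen and Randal-Williams \cite{MPPRW} made larger supports accessible. From them Wang \cite{Wang} derived a form of the ratios conjecture, and the one-level density for any given support once $q$ is large enough. Another proof of the latter is in \cite{LLOP}.

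In this paper we give one estimate that covers all $q$, $g$ and $\I$. Fix $A\geq1$ and put
$$\mathcal G(x)=\exp\bigl(-\tfrac12|x|\min(|x|,A\sigma)\bigr),$$
so that $\mathcal G(x)=e^{-x^2/2}$ for $|x|\leq A\sigma$. We show that for all real $x$,
\begin{equation}\label{main}
\Prob_{\Hgev}(S_\I>x\sigma)-\Prob_{\USp(2g)}(S_\I>x\sigma)\ll_A q^{-1/150}\,\frac{\mathcal G(x)}{\sigma}.
\end{equation}
For $m$ symmetric intervals and $\mathbf N=(N_{\I_1},\dots,N_{\I_m})$ we show that
\begin{equation}\label{TV}
\sum_{\mathbf n\in\Z^m}\left|\Prob_{\Hgev}(\mathbf N=\mathbf n)-\Prob_{\USp(2g)}(\mathbf N=\mathbf n)\right|\ll_m q^{-1/150}.
\end{equation}
The implied constants do not depend on $q$, $g$ or the intervals. Only the exponent in \eqref{main} can be improved: in no genus can $q^{-1/150}$ be replaced by $o(q^{-1/2})$ (Proposition~\ref{prop:sharp}).

For fixed $q$, the argument also gives
\begin{equation}\label{cramer}
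\Prob_{\Hgev}(S_\I>x\sigma)=\frac1{\sqrt{2\pi}}\int_x^\infty e^{-t^2/2}dt+O_A\left(\frac{\mathcal G(x)}\sigma\right).
\end{equation}
Thus the theorem of Faifman and Rudnick holds with error $O(1/\sigma)$, and the Gaussian tail is asymptotically correct for $x=o(\sigma)$. Both statements are optimal, because $S_\I$ takes its values in a translate of $2\Z$. Individual values satisfy the local limit estimate
\begin{equation}\label{LLT}
\Prob_{\Hgev}(N_\I=2k)=\frac{2}{\sigma\sqrt{2\pi}}\left(e^{-(2k-2g\beta)^2/2\sigma^2}+O\Bigl(\frac1\sigma+q^{-1/150}\Bigr)\right).
\end{equation}

In the local regime, \eqref{TV} shows that the conjectured limit law holds whenever $q$ and $g$ both tend to infinity, however slowly $q$ grows. The same is true of the GUE law for the spacings between the zeros of a typical curve (Corollary~\ref{cor:spacing}), which Katz and Sarnak obtained by letting $q\to\infty$ first. We do \emph{not} prove the conjecture for fixed $q$. There we show only that every limiting distribution, as $g\to\infty$, lies within $O(q^{-1/150})$ of the conjectured one in total variation.

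The proof squeezes a function of the counts between finite combinations of characters of $\USp(2g)$. As in \cite{Sawin1,BDPW}, small representations are treated by character sums and large ones by cohomology. Low frequencies are handled by Taylor expansions on successive scales, following Harper \cite{Harper} and Radziwi\l\l{} and Soundararajan \cite{RS}, with the band-limited localization of Arguin, Bourgade and Radziwi\l\l{} \cite{ABR}. Such methods have recently led to results akin to \eqref{cramer} for the Riemann zeta function, due to Hagen and Heap \cite{HH} and Hughes \cite{Hughes}. They determine a count only up to a bounded error.

To resolve the count exactly we need two further steps. The first is an expansion over tuples of zeros near the endpoints, truncated to a hyperbolic cross in the manner of Smolyak \cite{Smolyak}. It reaches accuracy $\epsilon$ with representations of dimension $\epsilon^{-O(g)}$, and this is what yields a power of $q$. The second is a bound, uniform in $g$, for the effect of the small primes on such an expansion. For this we use Hermite polynomials in the traces, as in \cite{Sawin2}, together with the boson--fermion correspondence.

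\section{Background on characters and traces}

\subsection{}
Write $G=\USp(2g)$, and let $\int F$ be the Haar mean of a class function $F$. Its mean over the classes $\Theta_Q$, $Q\in\Hgev$, is $\ave F$. The letter $C$ denotes a large constant that may change from one occurrence to the next. Until Section~\ref{sec:count} all constants are absolute.

Let $p_n(U)=\tr U^n$. If $\chi_Q$ is the quadratic character attached to $Q$, the explicit formula \cite[\S2.3]{FR} reads
\begin{equation}\label{explicit}
p_n(\Theta_Q)=-q^{-n/2}\Bigl(1+\sum_{\deg f=n}\Lambda(f)\chi_Q(f)\Bigr),\qquad n\geq1,
\end{equation}
the sum being over monic $f$.

\subsection{Characters}
The irreducible representations $V_\lambda$ of $G$ are indexed by the partitions $\lambda$ with $\ell(\lambda)\leq g$ parts. We write $\spc_\lambda$ for their characters. A \emph{polynomial} will mean a real polynomial in $p_1,p_2,\dots$, where $p_n$ is given \emph{weight} $n$. On $G$, a polynomial of weight at most $d$ is a combination of the $\spc_\lambda$ with $|\lambda|\leq d$. For a finite sum $F=\sum F_\lambda\spc_\lambda$ put
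$$\|F\|_\A=\sum_\lambda|F_\lambda|\dim V_\lambda .$$
This norm is submultiplicative, as one sees by decomposing tensor products. The symbol $\sum^*$ denotes a sum over ordered tuples of distinct indices $j_1,\dots,j_n\in\{1,\dots,g\}$.

\begin{lem}\label{lem:Anorm}
For $1\leq n\leq g$ we have $\|p_n\|_\A\leq(Cg/n)^n$. If $B_i\geq1$ and $0\leq\nu_i\leq B_ig$ are integers, then
$$\Bigl\|\sumd\prod_{i=1}^n2\cos(2\pi\nu_i\theta_{j_i})\Bigr\|_\A\leq2^nn!\prod_{i=1}^n(8B_i)^{2g}.$$
\end{lem}
\begin{proof}
We have $p_n=\sum_{j\geq1}(-1)^{j-1}j\,\tr\wedge^jU\cdot\tr\operatorname{Sym}^{n-j}U$. Hence for $0<x<1$,
$$\|p_n\|_\A\leq\min(n,2g)\,x^{-n}\Bigl(\frac{1+x}{1-x}\Bigr)^{2g}.$$
The first claim follows on taking $x=n/2g$. Taking $x=B/(B+1)$ gives $\|p_\nu\|_\A\leq2g\,e^g(3B)^{2g}\leq(8B)^{2g}$ for $\nu\leq Bg$, and this also holds for $p_0=2g$.

By inclusion--exclusion, the starred sum is a combination of terms indexed by the set partitions of $\{1,\dots,n\}$, with coefficients of total absolute value $n!$. A block $\mathfrak b$ contributes the factor $\sum_j\prod_{i\in\mathfrak b}2\cos(2\pi\nu_i\theta_j)$. This is a sum of $2^{|\mathfrak b|-1}$ traces $p_\nu$ with $\nu\leq g\sum_{\mathfrak b}B_i$, and $8\sum_{\mathfrak b}B_i\leq\prod_{\mathfrak b}8B_i$.
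\end{proof}

\subsection{The Gaussian model}
Let $\eta_n$ be $1$ for even $n$ and $0$ for odd $n$. We write $\E$ for the expectation when the $p_n$ are replaced by independent Gaussians of mean $-\eta_n$ and variance $n$; compare \cite{DS}. Put $\partial_n=n\,\partial/\partial p_n$. For a partition $\rho$, let $z_\rho$ be the order of the centralizer of a permutation of cycle type $\rho$, and put $\partial_\rho=\prod\partial_{\rho_i}$ and $s_\rho=\prod s_{\rho_i}$. The Hermite polynomials $H_\rho$, of weight $|\rho|$, are defined by
\begin{equation}\label{hermite}
\sum_\rho\frac{H_\rho}{z_\rho}s_\rho=\exp\sum_{n\geq1}\Bigl(\frac{s_n(p_n+\eta_n)}n-\frac{s_n^2}{2n}\Bigr).
\end{equation}

We recall the fermionic form of this model \cite[Lectures 4 and 5]{KR}. Let $\mathcal F$ be the real vector space with orthonormal basis $e_{k_1}\wedge e_{k_2}\wedge\cdots$, where $k_1>k_2>\cdots$ are integers that are eventually consecutive. Let $\an_k^*$ be exterior multiplication by $e_k$ and $\an_k$ its adjoint. A finite sum $\sum y_k\an_k$ has operator norm $(\sum y_k^2)^{1/2}$. For $n\neq0$ the operators $\alpha_n=\sum_k\an_{k-n}^*\an_k$ satisfy $\alpha_n^*=\alpha_{-n}$ and
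\begin{equation}\label{comm}
[\alpha_n,\alpha_{n'}]=n\delta_{n,-n'},\qquad[\alpha_n,\an_k^*]=\an^*_{k-n},\qquad[\alpha_n,\an_k]=-\an_{k+n}.
\end{equation}
The vector $\vac=e_g\wedge e_{g-1}\wedge\cdots$ is killed by $\alpha_n$ for $n>0$. The symmetric operators $\pp_n=\alpha_n+\alpha_{-n}-\eta_n$ commute. With $\alpha_{\pm\rho}=\prod\alpha_{\pm\rho_i}$, the first relation in \eqref{comm} gives, for every polynomial $\Psi$ and $n>0$,
\begin{equation}\label{boson}
(\Psi(\pp)\vac,\vac)=\E\Psi,\qquad H_\rho(\pp)\vac=\alpha_{-\rho}\vac,\qquad[\alpha_n,\Psi(\pp)]=(\partial_n\Psi)(\pp).
\end{equation}
The vectors $\alpha_{-\rho}\vac$ are orthogonal, with squared norms $z_\rho$.

For $k\geq1$ identify $e_k$ with the function $2\sin2\pi k\theta$. These functions form an orthonormal basis of $L^2[0,\frac12]$. By Weyl's formulas, multiplication by $\det(e_{g+1-i}(\theta_j))/\sqrt{g!}$ maps class functions isometrically to antisymmetric functions on $[0,\frac12]^g$, and sends $\spc_\lambda$ to $e_{\lambda_1+g}\wedge\cdots\wedge e_{\lambda_g+1}$. Appending $e_0\wedge e_{-1}\wedge\cdots$, we get an isometry $\iota$ from the span of the characters into $\mathcal F$, with $\iota1=\vac$.

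\begin{lem}\label{lem:iota}
If $\Psi$ has weight at most $g$, then $\iota\Psi=\Psi(\pp)\vac$. The $H_\rho$ with $|\rho|\leq g/2$ form an orthogonal basis for the span of the $\spc_\lambda$ with $|\lambda|\leq g/2$, and $\int H_\rho^2=z_\rho$.
\end{lem}
\begin{proof}
For the first claim it suffices to show that $\iota(p_n\spc_\lambda)=\pp_n\iota\spc_\lambda$ when $n+|\lambda|\leq g$. In that case $e_1,\dots,e_n$ all occur in $\iota\spc_\lambda$. Multiplication by $p_n$ replaces one factor $e_k$, $k\geq1$, at a time by the function $e_{k+n}+2\sin2\pi(k-n)\theta$. The second summand is $e_{k-n}$ if $k>n$, and zero if $k=n$. If $k<n$ it is $-e_{n-k}$, which repeats another factor unless $n=2k$. This accounts for the term $-\eta_n$. The remaining terms of $\alpha_n+\alpha_{-n}$ move a factor into or out of the range $k\leq0$, or within it, and they all repeat a factor. The second claim follows from \eqref{boson} and a count of dimensions.
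\end{proof}

\section{Averaging over $\Hgev$}

\subsection{Small representations}
For a prime $P\in\FF_q[x]$ put $|P|=q^{\deg P}$. Let $\xi_P\in\{0,\pm1\}$ be independent symmetric random variables with $\Prob(\xi_P=0)=1/(|P|+1)$, as in \cite{KuR}. Extend $\xi$ completely multiplicatively, and write $\E_\xi$ for the expectation.

\begin{lem}\label{lem:chi}
For monic $f$ we have $\ave{\chi_Q(f)}=\E_\xi\xi_f+O(2^{\deg f}q^{-g-1})$.
\end{lem}
\begin{proof}
If $f$ is not a square, then $\E_\xi\xi_f=0$ and the bound is \cite[Lemma 3.1]{FR}. If $f$ is a square, then $\sum_Q\chi_Q(f)$ is the coefficient of $z^{2g+2}$ in
$$\frac{1-qz^2}{1-qz}\prod_{P\mid f}(1+z^{\deg P})^{-1}.$$
The pole at $1/q$ gives the main term, since $\#\Hgev=(1-\frac1q)q^{2g+2}$. On $|z|=q^{-1/2}$ each factor of the product has modulus less than $4$, so the function is $O(2^{\deg f})$ there.
\end{proof}

For $b\geq1$ put
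$$\DD(b)=\sum_{0<|\rho|\leq g/2}\frac{|\ave{H_\rho}|}{z_\rho}\,b^{\ell(\rho)}.$$

\begin{prop}\label{prop:small}
We have $\DD(b)\leq\exp(Cb^4q^{-1/2})-1$.
\end{prop}
\begin{proof}
Give power series in $s_1,s_2,\dots$ the submultiplicative norm $\|\sum D_\rho s_\rho\|=\sum|D_\rho|b^{\ell(\rho)}$. We first replace $\chi_Q$ by $\xi$ in \eqref{explicit}. The expectation of \eqref{hermite} is then
$$D=\exp\Bigl(-\sum_n\frac{s_n}{nq^{n/2}}-\sum_d\frac{s_d^2-s_{2d}}{2d}\Bigr)\prod_PD_P,\qquad
D_P=\E_\xi\exp\Bigl(-\sum_{k\geq1}\frac{s_{k\deg P}\,\xi_P^k}{k|P|^{k/2}}\Bigr).$$
For $P$ of degree $d$ we claim that
$$\Bigl\|D_P\exp\Bigl(-\frac{s_d^2-s_{2d}}{2|P|}\Bigr)-1\Bigr\|\leq\exp(Cb^4|P|^{-2})-1.$$
If $b^2\leq|P|$, Taylor expansion and the symmetry of $\xi_P$ give
$$D_P=1+\frac{s_d^2-s_{2d}}{2|P|}+O(b^4|P|^{-2}),$$
which proves the claim. If $b^2>|P|$, both exponents have norm $O(b^2/|P|)$ and the claim is immediate. There are $q^d/d+O(q^{d/2})$ primes of degree $d$, and $\sum_P|P|^{-2}\ll1/q$. Therefore $\|D-1\|\leq\exp(Cb^4q^{-1/2})-1$.

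It remains to bound the effect of the replacement. By Lemma~\ref{lem:chi} and $\sum_{\deg f=n}\Lambda(f)=q^n$, it changes the mean of a monomial $\prod p_{n_i}$ by $O(q^{-g-1}\prod2(2\sqrt q)^{n_i})$. Majorize \eqref{hermite} coefficientwise and put $s_n=b(2q)^{-n}$. The total change in the terms with $|\rho|\leq g/2$ is then
$$\ll\frac{(2q)^{g/2}}{q^{g+1}}\exp\sum_{n\geq1}\Bigl(\frac{2b}{q^{n/2}}+\frac{b+b^2}{(2q)^n}\Bigr)\ll\frac1q\exp(Cb^2q^{-1/2}),$$
which is acceptable.
\end{proof}

\subsection{Large representations}
The braid group $B_{2g+1}$ acts on $V_\mu$ through the monodromy of the curves $y^2=Q(x)$ with $\deg Q=2g+1$. Let $\mathcal C$ be the variety over $\FF_q$ of monic square-free polynomials of that degree, so that $\mathcal C(\FF_q)=\Hodd$. On the base of a family of curves of genus $g$, let $\mathbb V_\mu$ be the associated lisse sheaf of weight zero, whose trace function is $\spc_\mu(\Theta)$. Cohomology is taken over $\overline\FF_q$. We quote the following facts.
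\begin{enumerate}
\item $H_k(B_{2g+1},V_\mu)$ equals the stable homology $H_k(B_\infty,V_\mu)$ for all $\mu$ and all $k\leq(2g-34)/34$ \cite[Proposition 1.5]{MPPRW}.
\item $H_k(B_\infty,V_\mu)=0$ for $k<|\mu|/4$ \cite[Theorem 7.0.2]{BDPW}.
\item For odd $q$, the group $H_c^{2(2g+1)-k}(\mathcal C,\mathbb V_\mu)$ has the same dimension as $H_k(B_{2g+1},V_\mu)$, and these dimensions have sum $O(4^g\dim V_\mu)$. This is the comparison theorem of \cite{BDPW} (see also \cite[\S3.2]{LLOP}) together with \cite[Lemma 11.3.13]{BDPW}.
\item $H_0(B_{2g+1},V_\mu)=0$ for $\mu\neq\emptyset$, since the monodromy group has finite index in $\operatorname{Sp}(2g,\Z)$ \cite{ACampo}.
\end{enumerate}
They concern polynomials of odd degree, so we must pass to even degree. Put
$$\kappa=\max(1,\lfloor g/17\rfloor),\qquad\text{so that }g\leq33\kappa.$$

\begin{prop}\label{prop:large}
If $|\lambda|>g/2$, then $|\ave{\spc_\lambda}|\leq C^gq^{-\kappa/2}\dim V_\lambda$.
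\end{prop}
\begin{proof}
Let $\mu\neq\emptyset$ have even size $|\mu|>g/2-1$. By the facts above, $H^i_c(\mathcal C,\mathbb V_\mu)=0$ for $i>2(2g+1)-\kappa$. Let $\mathcal B$ be the variety of square-free binary forms $R$ of degree $2g+2$, and let $\mathcal B'\to\mathcal B$ be the finite \'etale cover obtained by marking a root in $\mathbb P^1$. The closed subvariety of $\mathcal B'$ on which the root is $\infty$ is $\mathbb G_m\times\mathcal C$. Moving the root to $\infty$ identifies its complement with $\mathbb A^1\times\mathbb G_m\times\mathcal C$. Since $|\mu|$ is even, quadratic twists do not affect $\mathbb V_\mu$, so on both pieces it is pulled back from $\mathcal C$.

By the K\"unneth formula and excision, $H_c^i(\mathcal B',\mathbb V_\mu)$ vanishes for $i>2(2g+3)-\kappa$, and the total dimension is $O(4^g\dim V_\mu)$. The same holds for the direct summand $H_c^i(\mathcal B,\mathbb V_\mu)$. The trace formula and Deligne's bound \cite{Deligne} give
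\begin{equation}\label{deligne}
q^2\Bigl|\sum_{\Hodd}\spc_\mu\Bigr|+\Bigl|\sum_{\mathcal B(\FF_q)}\spc_\mu\Bigr|\ll4^gq^{2g+3-\kappa/2}\dim V_\mu.
\end{equation}

The points of $\mathcal B(\FF_q)$ are the forms $R=cQ$ with $c\in\FF_q^\times$ and $Q\in\Hgev\cup\Hodd$. We have $\Theta_{cQ}=\chi(c)\Theta_Q$, where $\chi$ is the quadratic character of $\FF_q$. If $|\lambda|$ is even, then
$$\sum_{\Hgev}\spc_\lambda=\frac1{q-1}\sum_{\mathcal B(\FF_q)}\spc_\lambda-\sum_{\Hodd}\spc_\lambda,$$
and \eqref{deligne} gives the result.

If $|\lambda|$ is odd, we use the action of $\operatorname{GL}_2(\FF_q)$ and the identity $\sum_{x\in\mathbb P^1(\FF_q)}\chi(R(x))=-\sqrt q\,p_1(\Theta_R)$. They give
$$(q-1)\sum_{\Hgev}\spc_\lambda=\sum_{R\in\mathcal B(\FF_q)}\chi(R(\infty))\spc_\lambda(\Theta_R)=-\frac{\sqrt q}{q+1}\sum_{\mathcal B(\FF_q)}p_1\spc_\lambda.$$
Now $p_1\spc_\lambda$ is a sum of characters $\spc_\mu$ with $|\mu|=|\lambda|\pm1$, of total dimension $2g\dim V_\lambda$, and we apply \eqref{deligne} to each. The trivial character can occur only if $g=1$. Then $\kappa=1$, and the factor $\sqrt q/(q+1)$ already supplies the saving.
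\end{proof}

\section{Comparison with Haar measure}

For a finite combination $F$ of characters, put
$$\LL(F)=\sum_{0<|\rho|\leq g/2}\frac{\ave{H_\rho}}{z_\rho}\int FH_\rho.$$
Lemma~\ref{lem:iota} and Proposition~\ref{prop:large} give
\begin{equation}\label{compare}
\ave F=\int F+\LL(F)+O\bigl(C^gq^{-\kappa/2}\|F\|_\A\bigr),
\end{equation}
and the error term is absent if $F$ has weight at most $g/2$. To bound $\LL(F)$ we measure polynomials by
$$[\Psi]_b=\sup_\rho b^{-\ell(\rho)}\bigl(\E(\partial_\rho\Psi)^2\bigr)^{1/2},$$
the empty partition being included. In the second part of the next proposition, no restriction is placed on the frequencies of the dependence on $t$.

\begin{prop}\label{prop:fock}
Let $\Psi$ be a polynomial of weight at most $g/2$.

i) We have $\int\Psi H_\rho=\E\partial_\rho\Psi$ for $|\rho|\leq g/2$.

ii) Let $n\geq0$. For $t\in(\R/\Z)^n$, let $\Psi_t$ be a polynomial of weight at most $g/2$ whose coefficients are trigonometric polynomials, even in each $t_i$. Put
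$$F=\Psi\sumd\Psi_{(\theta_{j_1},\dots,\theta_{j_n})},\qquad\mathcal N=(4g)^n[\Psi]_b\int_{[0,1]^n}[\Psi_t]_b\,dt.$$
Then $|\int F|\leq\mathcal N$ and $|\LL(F)|\leq\DD(2b+2n)\,\mathcal N$.
\end{prop}
\begin{proof}
Part i) follows from Lemma~\ref{lem:iota} and \eqref{boson}. For part ii), put $\an(\theta)=\sum_{k=1}^{2g}e_k(\theta)\an_k$, an operator of norm at most $\sqrt{8g}$, and
$$O_t=\an(t_n)^*\cdots\an(t_1)^*\an(t_1)\cdots\an(t_n).$$
If $F_1$ and $F_2$ have weight at most $g$, then $\iota F_1$ and $\iota F_2$ involve only the $e_k$ with $k\leq2g$. On such vectors $\an(\theta)$ evaluates one variable of the antisymmetric function at $\theta$, and multiplies by the square root of the number of variables. So for continuous $h$,
$$\int F_1F_2\sumd h(\theta_{j_1},\dots,\theta_{j_n})=\int_{[0,1/2]^n}h(t)\,(O_t\iota F_1,\iota F_2)\,dt.$$
Take $F_2=\Psi H_\rho$ with $|\rho|\leq g/2$. By linearity and Lemma~\ref{lem:iota},
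$$\int FH_\rho=\int_{[0,1/2]^n}\bigl(\alpha_\rho\Psi(\pp)O_t\Psi_t(\pp)\vac,\vac\bigr)\,dt.$$
Move each $\alpha_{\rho_i}$ to the right, where it kills $\vac$. The surviving terms are indexed by the ways of assigning each part of $\rho$ to one of the $2n+2$ factors, with which a commutator is taken. On $\Psi$ or $\Psi_t$ the commutator is a derivative, by \eqref{boson}. On a factor of $O_t$ it shifts the coefficients, by \eqref{comm}, and leaves the operator norm unchanged. By the Cauchy--Schwarz inequality, a term in which $j$ parts are assigned to the polynomials is at most $b^j(8g)^n[\Psi]_b[\Psi_t]_b$ in absolute value. Hence $|\int FH_\rho|\leq(2b+2n)^{\ell(\rho)}\mathcal N$.
\end{proof}

\section{Counting functions}\label{sec:count}

From now on we fix $m$ and $A$, and constants may depend on them.

\subsection{Jackson kernels}
For $t\in\R/\Z$ let $|t|$ be its distance from $0$. For real $N>0$ let $J_N$ be the multiple of $(\sin\pi Mt/\sin\pi t)^4$, $M=\lfloor N/2\rfloor+1$, that has integral $1$. It is an even trigonometric polynomial of degree at most $N$, and
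$$0\leq J_N(t)\ll M(1+M|t|)^{-4}.$$
Let $h\colon\R/\Z\to\R^m$ have bounded variation and be continuous from one side at each point. Define
$$\osc_Nh(\theta)=\int(1+N|\theta-t|)^{-2}\,|dh|(t).$$
This function decreases as $N$ increases, and its integral is $O(N^{-1}\int|dh|)$.

\begin{lem}\label{lem:jackson}
For $N'\geq N$ we have
$$\int|h(\theta)-h(\theta-t)|J_N(t)\,dt\ll\osc_Nh(\theta),\qquad(\osc_Nh)*J_{N'}\asymp\osc_Nh.$$
\end{lem}
\begin{proof}
The difference $|h(\theta)-h(\theta-t)|$ is at most the $|dh|$-measure of $\{t':|\theta-t'|\leq|t|\}$, and $\int_{|t|\geq s}J_N\ll(1+Ns)^{-2}$. This gives the first bound. A shift by $t$ changes $\osc_Nh$ by a factor between $(1+N|t|)^{-2}$ and $(1+N|t|)^2$. Since $\int(1+N|t|)^2J_{N'}(t)\,dt\ll1$, the second follows.
\end{proof}

\subsection{Scales}
Let $f=(\mathbf 1_{\I_1},\dots,\mathbf 1_{\I_m})$ and $S=(S_{\I_1},\dots,S_{\I_m})$. For an even function $h$ write $\tr h=2\sum_{j=1}^gh(\theta_j)$, so that $S=\tr f-2g\widehat f(0)$. If $h$ is a trigonometric polynomial, then $\tr h=2g\widehat h(0)+2\sum_{n\geq1}\widehat h(n)p_n$.

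Let $W\geq W_0$ be an integer, where $W_0$ is a sufficiently large integer constant. No other constant depends on $W$. For $l\geq0$ put
$$M_l=2^lW,\qquad K_l=\frac g{100M_l},\qquad d_l=\lceil2^{9l/10}W\rceil.$$
A \emph{form of scale} $l$ is a sum $\sum_{1\leq n\leq K_l}y_np_n$ with real coefficients $y_n\ll1/K_l$. It is zero if $K_l<1$. Put
$$X_l=\tr(f*J_{K_l}-f*J_{K_{l+1}}),\qquad X_{\geq l}=\sum_{i\geq l}X_i,\qquad X=X_{\geq0}.$$
Let $Z_l$ be $\tr((\osc_{K_l}f)*J_{K_l})$ with its constant term, which is $O(M_l)$, removed. By Lemma~\ref{lem:jackson} both functions under the trace have $L^1$ norm $O(1/K_l)$. Hence the set $\mathcal Y_l$, consisting of $Z_l$ and the coordinates of $X_l$, consists of forms of scale $l$.

Call the scale $l$ \emph{good} at $U$ if $|Y(U)|\leq M_l^{4/5}$ for all $Y\in\mathcal Y_l$. Let $G_l$ be the set of $U$ for which $l$ is the least integer $\geq0$ such that all scales $\geq l$ are good. These sets partition $G$. By Lemma~\ref{lem:jackson} we have $|S-X_{\geq i}|\ll\tr\osc_{K_i}f$, and on $G_l$ we have $\tr\osc_{K_l}f\ll M_l$. Therefore
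\begin{equation}\label{apriori}
|S-X_{\geq i}|\ll\tr\osc_{K_i}f\ll M_l\qquad\text{on }G_l,\text{ for }0\leq i\leq l.
\end{equation}
In particular $|X_i|\ll M_l$ on $G_l$ for $i<l$.

\section{Taylor polynomials}

\subsection{}
Fix a constant $a$, large in terms of $m$ and $A$. Let $v$ be a positive function on $\R^m$ with $v(y+z)\leq e^{a|z|}v(y)$. For smooth $\phi\colon\R^m\to\R$ put
$$\|\phi\|_v=\sup_{\nu,y}\frac{|\partial^\nu\phi(y)|}{a^{|\nu|}v(y)},$$
and let $\|\phi\|'_v$ be the same supremum over the multi-indices $\nu\neq0$. Translation by $z$, written $e^{z\cdot\nabla}$, multiplies both by at most $e^{a|z|}$. For an operator $R$, let $\op R$ be the best constant in $\|R\phi\|_v\leq\op R\|\phi\|'_v$. It is submultiplicative, and $\op{z\cdot\nabla}\ll|z|$.

Let $\mathsf T_d(z)=\sum_{j<d}(z\cdot\nabla)^j/j!$. For $d\geq1$, Taylor's formula with integral remainder gives
\begin{equation}\label{taylor}
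\mathsf T_d(z)=e^{z\cdot\nabla}(1-R_d(z)),\qquad\op{R_d(z)}\leq\frac{(C|z|)^d}{d!}e^{a|z|}\leq2^{-d}e^{C|z|}.
\end{equation}
Define the polynomial
$$T_l\phi=\Bigl(\prod_{i\geq l}\mathsf T_{d_i}(X_i)\,\phi\Bigr)(0).$$
Its weight is at most $\sum(d_i-1)K_i\leq\frac g{100}\sum2^{-i/10}<0.15g$. Put $\delta=W^{-W/10}$.

\begin{lem}\label{lem:pointwise}
On $G_l$ we have
$$|T_l\phi-\phi(X_{\geq l})|\leq\delta\|\phi\|'_v\,v(X_{\geq l}),\qquad|T_0\phi-\phi(X_{\geq l})|\leq e^{CM_l}\|\phi\|'_v\,v(X_{\geq l}).$$
Moreover $\|T_0\phi\|_\A\leq W^{Cg}\|\phi\|_v\,v(0)$.
\end{lem}
\begin{proof}
By \eqref{taylor}, $T_l\phi$ is the value of $\prod_{i\geq l}(1-R_{d_i}(X_i))\phi$ at $X_{\geq l}$. For $i\geq l$ we have $|X_i|\ll M_i^{4/5}\leq W^{-1/5}d_i$, so $\op{R_{d_i}(X_i)}\leq(CW^{-1/5})^{d_i}$. This gives the first bound.

For the second we must also apply the $\mathsf T_{d_i}(X_i)$ with $i<l$. By \eqref{apriori},
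$$1+\op{\mathsf T_{d_i}(X_i)-1}\leq\sum_{j<d_i}\frac{(CM_l)^j}{j!}\leq\Bigl(\frac{CM_l}{d_i}\Bigr)^{d_i}\leq e^{C\sqrt{d_iM_l}},$$
and $\sum_{i<l}\sqrt{d_i}\ll\sqrt{M_l}$.

Finally, when $K_i\geq1$, Lemma~\ref{lem:Anorm} shows that the coordinates of $X_i$ have $\A$-norm at most $(CM_i)^{K_i}$. The last claim follows, because $\sum d_iK_i\log M_i\ll g\log W$.
\end{proof}

\begin{lem}\label{lem:gauss}
In the Gaussian model the following hold.

i) $\E|T_0\phi-\phi(X)|\ll\|\phi\|_v'\,\E v(X)$, and $\E|\partial_\rho T_0\phi|\leq C^{\ell(\rho)}\|\phi\|'_v\,\E v(X)$ for $\rho\neq\emptyset$.

ii) $[T_0\phi]_C\ll\|\phi\|_v(\E v(X)^2)^{1/2}$.

iii) If $Y\in\mathcal Y_l$ and $M=M_l$, then
$$[Y^MT_{l+1}\phi]_{CM^{1/4}}\leq C^MM^{3M/4}\|\phi\|_v(\E v(X)^2)^{1/2}.$$
\end{lem}
\begin{proof}
Forms of scales $i$ and $i'$ have bounded means and covariance $O(2^{-|i-i'|})$. For any linear combination $Y$ of the $p_n$,
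$$\E\bigl(v(X)e^Y\bigr)=e^{\E Y+\frac12\Var Y}\,\E v\bigl(X+\Cov(X,Y)\bigr).$$
Using $e^{|y|}\leq e^y+e^{-y}$, we deduce that for finitely many forms $Y_j$, boundedly many from each scale, and for $c_j\geq0$,
\begin{equation}\label{CM}
\E\Bigl(v(X)\exp\sum_jc_j|Y_j|\Bigr)\leq\exp\Bigl(C\sum_j(1+c_j^2)\Bigr)\E v(X).
\end{equation}
The same holds with $v^2$ in place of $v$.

We have $\partial_n\mathsf T_d(X_i)=(\partial_nX_i\cdot\nabla)\mathsf T_{d-1}(X_i)$, where $\mathsf T_0=0$, and
$$\sum_i|\partial_nX_i|\ll\sum_{K_i\geq n}n/K_i\ll1.$$
Since $\mathsf T_1=1$, it follows from \eqref{taylor} that $|\partial_\rho T_l\phi|$ is at most $C^{\ell(\rho)}\|\phi\|_v$ times a convex combination of expressions
$$v(X)\prod_i\bigl(1+2^{-d_i'}e^{C|X_i|}\bigr).$$
Here $d_i'\geq1$, and $d_i'=d_i$ for all but at most $l+\ell(\rho)$ indices. If $\rho\neq\emptyset$ we may replace $\|\phi\|_v$ by $\|\phi\|'_v$. Likewise $|T_0\phi-\phi(X)|$ is at most $\|\phi\|_v'$ times the expression with all $d_i'=d_i$. Expand the product and apply \eqref{CM} to each term. In either $L^1$ or $L^2$, the norm of the expression is at most that of $v(X)$ times
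$$\prod_i(1+C2^{-d_i'})\leq C^{l+\ell(\rho)+1}.$$
This proves i) and ii).

For iii), put $s=M^{1/4}$. If $j=\ell(\rho)\leq M$, then
$$|\partial_\rho Y^M|\leq C^jM!\frac{|Y|^{M-j}}{(M-j)!}\leq(Cs)^jM^{3M/4}e^{s|Y|},$$
and the derivative vanishes for $j>M$. Apply the Leibniz rule. By \eqref{CM}, the additional factor $e^{s|Y|}$ costs at most $e^{Cs^2}$.
\end{proof}

\subsection{Factorization}
Let $y_0,\tau\in\R^m$ with $|\tau|\leq A$, and put
\begin{equation}\label{defw}
w(y)=e^{\tau\cdot(y-y_0)}(1+|y-y_0|)^{-2m},\qquad\ww=\E w(X).
\end{equation}
We want errors proportional to the $L^1$ norm $\ww$, whereas Proposition~\ref{prop:fock} involves a product of two $L^2$ norms. So we write our functions as products.

Fix a real Schwartz function $\gamma$ on $\R^m$ with $\int\gamma^2=1$ and with compactly supported Fourier transform. Then $|\partial^\nu\gamma(y)|\leq C^{|\nu|+1}(1+|y|)^{-4m}$. The function
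$$u(y)=e^{\tau\cdot(y-y_0)/2}\int\gamma(z)^2(1+|y-y_0-z|)^{-m}dz$$
satisfies $u^2\asymp w$ and $\|u\|_{\sqrt w}\ll1$. By Lemma~\ref{lem:pointwise},
\begin{equation}\label{square}
w(X_{\geq l})\ll(T_lu)^2\qquad\text{on }G_l.
\end{equation}

For $z\in\R^m$ and $\|\phi\|_w<\infty$, put
\begin{gather*}
u_z(y)=e^{\tau\cdot(y-z)/2}\gamma(y-z),\qquad\phi_z(y)=e^{-\tau\cdot(y-z)/2}\gamma(y-z)\phi(y),\\
v_z(y)=e^{\tau\cdot(y-z)/2}(1+|y-z|)^{-2m}.
\end{gather*}
Then $\phi=\int u_z\phi_z\,dz$. If the norms attached to $v_z$ are formed with $2a$ in place of $a$, we have
\begin{equation}\label{factor}
\|u_z\|_{v_z}\ll1,\qquad\|\phi_z\|_{v_z}\ll w(z)\|\phi\|_w,\qquad\int w(z)v_z(y)^2dz\ll w(y).
\end{equation}
Define the polynomial $T^\sharp\phi=\int T_0u_z\cdot T_0\phi_z\,dz$, which is linear in $\phi$. Lemma~\ref{lem:pointwise} and \eqref{factor} give
\begin{align}
|T^\sharp\phi-\phi(X)|&\ll\delta\|\phi\|_w\,w(X)&&\text{on }G_0,\label{sharp1}\\
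|T^\sharp\phi|&\leq e^{CM_l}\|\phi\|_w\,w(X_{\geq l})&&\text{on }G_l,\label{sharp2}\\
\|T^\sharp\phi\|_\A&\leq W^{Cg}\|\phi\|_w\,w(0).\label{sharp3}
\end{align}

\section{A sum over tuples of zeros}

Let $\Phi$ satisfy $\|\Phi\|'_w\leq1$. In this section we approximate $\Phi(S)$ on all of $G$. Operator norms refer to $w$.

Put $r=2(f-f*J_{K_0})$ and $\psi(\theta)=e^{r(\theta)\cdot\nabla}-1$. Then $S=X+\sum_{j=1}^gr(\theta_j)$, so
\begin{equation}\label{product}
\Phi(S)=\Bigl(\prod_{j=1}^g(1+\psi(\theta_j))\,\Phi\Bigr)(X).
\end{equation}
The function $r$ and its total variation are bounded. Hence $\op{\psi(\theta)}\ll|r(\theta)|$ and $\op{\psi(\theta)-\psi(\theta')}\ll|r(\theta)-r(\theta')|$. For $k\geq0$ put
$$\psi_k=\psi*J_{2^kg},\qquad\Delta_k=\psi_k-\psi_{k-1},\qquad\text{where }\psi_{-1}=0.$$
With a suitable constant $C$, put
$$\omega_0=C(\osc_{K_0}f)*J_{K_0},\qquad\omega_k=C(\osc_{2^kg}r)*J_{2^kg}\quad(k\geq1).$$
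Both $\Delta_k$ and $\omega_k$ are even trigonometric polynomials of degree at most $2^kg$. Lemma~\ref{lem:jackson} gives
\begin{equation}\label{omega}
\op{\Delta_k}\leq\min(\omega_0,\omega_k),\qquad\op{\psi-\psi_{k-1}}\leq\omega_k,\qquad g\int_0^1\omega_k\ll\frac W{2^k}.
\end{equation}

For a tuple $\kk=(k_1,\dots,k_n)$ of non-negative integers, define its \emph{cost} to be $c(\kk)=\sum(k_i+3)$, and put
$$F_\kk=\frac1{n!}\sumd T^\sharp\bigl(\Delta_{k_1}(\theta_{j_1})\cdots\Delta_{k_n}(\theta_{j_n})\Phi\bigr),\qquad
\Omega_\kk=\frac1{n!}\sumd\prod_{i=1}^n\omega_{k_i}(\theta_{j_i}).$$
The empty tuple has cost $0$ and $\Omega_\emptyset=1$. Given an integer $L\geq0$, our approximation to $\Phi(S)$ is
$$F=T_0\Phi+\sum_{0<c(\kk)\leq L}F_\kk.$$

\begin{prop}\label{prop:sandwich}
On all of $G$ we have $|\Phi(S)-F|\leq E+\sum_{l\geq0}E_l$, where
\begin{align*}
E&=e^{CW}(T_0u)^2\Bigl(\delta\sum_{c(\kk)\leq L}\Omega_\kk+\sum_{L<c(\kk)\leq L+3}\Omega_\kk\Bigr),\\
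E_l&=2^Le^{CM_l}M_l^{-8M_l/5}\sum_{Y\in\mathcal Y_l}\bigl(Y^{M_l}T_{l+1}u\bigr)^2.
\end{align*}
\end{prop}
\begin{proof}
Suppose first that $U\in G_0$. Expand the product in \eqref{product} one factor at a time. Suppose that the factors already expanded have contributed a tuple $\kk'$ of cost at most $L$. Let $k\geq0$ be least with $c(\kk',k)>L$, and write the next factor as
$$1+\sum_{0\leq i<k}\Delta_i+(\psi-\psi_{k-1}).$$
If the last summand is chosen, leave the remaining factors unexpanded. In this way the product becomes
$$\sum_{c(\kk)\leq L}\ \sum_{j_1<\dots<j_n}\ \prod_{i=1}^n\Delta_{k_i}(\theta_{j_i})$$
plus a sum of remainders
$$\prod_{i<n}\Delta_{k_i}(\theta_{j_i})\cdot(\psi-\psi_{k_n-1})(\theta_{j_n})\cdot\prod_{j>j_n}(1+\psi(\theta_j)).$$
There is at most one remainder for each choice of $j_1<\dots<j_n$ and of $\kk$ with $L<c(\kk)\leq L+3$. By \eqref{apriori}, the last product is a translation by a vector of length $O(W)$.

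All these operators commute, and the cost is symmetric in the $k_i$. So after summing over $\kk$ we may replace $\sum_{j_1<\dots<j_n}$ by $\frac1{n!}\sum^*$, both in the main terms and in the bounds for the remainders. By \eqref{omega}, the remainders contribute at most $e^{CW}w(X)\sum_{L<c(\kk)\leq L+3}\Omega_\kk$ to \eqref{product}. By Lemma~\ref{lem:pointwise} and \eqref{sharp1}, the main terms differ from $F$ by $O(\delta w(X)\sum_{c(\kk)\leq L}\Omega_\kk)$. Now \eqref{square} gives $|\Phi(S)-F|\leq E$.

Suppose next that $U\in G_{l+1}$. Each of
$$|\Phi(S)-\Phi(X_{\geq l+1})|,\qquad|T_0\Phi-\Phi(X_{\geq l+1})|,\qquad|F_\kk|$$
is at most $e^{CM_l}w(X_{\geq l+1})$. For the first this follows from \eqref{apriori}, and for the second from Lemma~\ref{lem:pointwise}. For the third, use \eqref{sharp2}, \eqref{omega} and
$$\frac1{n!}\sumd\prod_{i=1}^n\omega_0(\theta_{j_i})\leq\exp\sum_j\omega_0(\theta_j)\leq e^{CM_l}.$$
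There are at most $2^L$ tuples of cost at most $L$. The scale $l$ is not good, so $(Y/M_l^{4/5})^{2M_l}\geq1$ for some $Y\in\mathcal Y_l$. With \eqref{square}, this gives $|\Phi(S)-F|\leq E_l$.
\end{proof}

\section{Expected values}

\begin{lem}\label{lem:means}
With the notation of Proposition~\ref{prop:sandwich},
\begin{align}
\sum_{l\geq0}\Bigl(\ave{E_l}+\int E_l\Bigr)&\leq2^LW^{-W/20}\,\ww,\label{mean1}\\
\int E+|\LL(E)|&\leq\bigl(1+\DD(C+L)\bigr)e^{CW}\bigl(\delta+2^{-19L/20}\bigr)\ww,\label{mean2}\\
|\LL(F)|&\leq\DD(C+L)\,e^{CW}\,\ww,\label{mean3}\\
\|F-T_0\Phi\|_\A+\|E\|_\A&\leq e^{CW}(W+L)^{Cg}\,2^{2gL}\,\ww.\label{mean4}
\end{align}
\end{lem}
\begin{proof}
The polynomial $E_l$ has weight at most $0.32g$, so \eqref{compare} holds for it without error. Apply Proposition~\ref{prop:fock} with $n=0$ and $b=CM_l^{1/4}$. By Proposition~\ref{prop:small} we have $\DD(2b)\leq e^{CM_l}$. Lemma~\ref{lem:gauss}~iii) then gives
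$$\ave{E_l}+\int E_l\leq2^Le^{CM_l}M_l^{(3/2-8/5)M_l}\,\ww.$$
Summing over $l$ gives \eqref{mean1}.

Put $\mu_\kk=\frac1{n!}\prod_i\bigl(4g\int_0^1\omega_{k_i}\bigr)$. By \eqref{omega},
\begin{equation}\label{rankin}
\sum_\kk2^{19c(\kk)/20}\mu_\kk\leq\exp\Bigl(CW\sum_{k\geq0}2^{-k/20}\Bigr)\leq e^{CW}.
\end{equation}
The tuples that occur have $n\leq L/3+1$. Apply Proposition~\ref{prop:fock} to $(T_0u)^2\Omega_\kk$, with $b$ a constant. By Lemma~\ref{lem:gauss}~ii) we have $\mathcal N\ll\mu_\kk\ww$, and \eqref{mean2} follows from \eqref{rankin}.

By the definition of $T^\sharp$, the function $F_\kk$ is an integral over $z$ of functions to which Proposition~\ref{prop:fock} applies, with $\Psi=T_0u_z$. By \eqref{factor}, \eqref{omega} and Lemma~\ref{lem:gauss}~ii), they have $\mathcal N\ll\mu_\kk\,w(z)\,\E v_z(X)^2$. The integral of this over $z$ is $O(\mu_\kk\ww)$, by \eqref{factor}. Also $|\LL(T_0\Phi)|\leq\DD(C)\ww$, by Proposition~\ref{prop:fock}~i) and Lemma~\ref{lem:gauss}~i). This proves \eqref{mean3}.

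The Fourier coefficients of $\Delta_k$ and $\omega_k$ are bounded in norm by $\int_0^1\omega_k$, so their norms have sum $O(W)$. Lemma~\ref{lem:Anorm} with $B_i=2^{k_i}$, together with \eqref{sharp3} and Lemma~\ref{lem:pointwise}, shows that $F_\kk$ and $(T_0u)^2\Omega_\kk$ have $\A$-norm at most
$$(CW)^n\,2^{2gc(\kk)}\,W^{Cg}\,w(0).$$
Both vanish if $n>g$, and at most $(L+2)^g$ tuples have $n\leq g$ and $c(\kk)\leq L+3$. Finally $\E|X|\ll g$, so Jensen's inequality gives $w(0)\leq e^{a\E|X|}\ww\leq C^g\ww$. This proves \eqref{mean4}.
\end{proof}

\begin{thm}\label{thm:smooth}
Let $w$ and $\ww$ be as in \eqref{defw}, and suppose that $\|\Phi\|'_w\leq1$.

i) Take $W=W_0$. For every odd $q$, both $\ave{\Phi(S)}$ and $\int\Phi(S)$ are equal to $\E\Phi(X)+O(\ww)$.

ii) Let $q$ exceed a suitable constant $q_0$, and take $W=\lceil\log q/\sqrt{\log\log q}\,\rceil$. Then
$$\ave{\Phi(S)}-\int\Phi(S)\ll q^{-1/148}\,\ww.$$
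\end{thm}
\begin{proof}
For i) take $L=0$. Then $F=T_0\Phi$, and $E=e^{CW}(T_0u)^2(\delta+\frac12\tr\omega_0)$ has weight at most $0.31g$. So \eqref{compare} holds for both without error. By Proposition~\ref{prop:sandwich} and Lemma~\ref{lem:means}, both means of $\Phi(S)$ are $\int T_0\Phi+O(\ww)$. Finally $\int T_0\Phi=\E T_0\Phi=\E\Phi(X)+O(\ww)$, by Lemma~\ref{lem:gauss}~i).

For ii) take $L=\lfloor\frac1{140}\log_2q\rfloor$. As $q\to\infty$ we have $e^{CW}=q^{o(1)}$, while $W^{-W/20}$ is smaller than any power of $1/q$. Also $\DD(C+L)\leq q^{-1/2+o(1)}$. Hence the right sides of \eqref{mean1}, \eqref{mean2} and \eqref{mean3} are at most $q^{-19/2800+o(1)}\ww$, and $19/2800>1/148$. By \eqref{mean4} and $g\leq33\kappa$, the error terms in \eqref{compare} for $F-T_0\Phi$ and $E$ are at most
$$q^{o(1)}(\log q)^{Cg}q^{g/70-\kappa/2}\,\ww\leq q^{o(1)}\bigl((\log q)^{33C}q^{-1/35}\bigr)^\kappa\ww\leq q^{-1/40}\ww,$$
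uniformly in $g$. The claim now follows from Proposition~\ref{prop:sandwich}.
\end{proof}

\section{Conclusion}

We can now prove the results announced in the introduction.

\begin{thm}\label{main thm}
The estimates \eqref{main}, \eqref{TV} and \eqref{cramer} hold for all odd $q$, all $g\geq1$, all symmetric intervals of length in $(0,1)$ and all real $x$. The estimate \eqref{cramer} also holds for Haar measure.
\end{thm}
\begin{proof}
Fix an even smooth real function $\vartheta$, supported in $(-\frac34,\frac34)$, with $\sum_{j\in\Z}\vartheta(t+j)=1$. Then $\widehat\vartheta(j)=\delta_{j,0}$ for integers $j$.

The vector $S$ takes its values in a translate of $2\Z^m$. For a point $y_0$ of this translate, take $\tau=0$ and $\Phi(y_0+2y)=\prod_i\widehat\vartheta(y_i)$. Then $\Phi(S)$ is the indicator function of the event $S=y_0$, and $\|\Phi\|_w\ll1$. The sum of $\ww$ over all $y_0$ is bounded. So \eqref{TV} follows from Theorem~\ref{thm:smooth}~ii) when $q>q_0$, and it is trivial otherwise.

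Now let $m=1$. Let $y_0$ be the largest point of $2\Z-2g\beta$ that does not exceed $x\sigma$, and let $\tau=\operatorname{sgn}(x)\min(|x|/\sigma,A)$. Define the real function $\Phi$ by
$$\Phi(y_0+2y)=\int\vartheta(t)\frac{e^{zy}-1}{e^z-1}\,dt,\qquad z=2\tau+2\pi it.$$
Then $\Phi(y_0)=0$, and $\Phi(y_0+2j+2)-\Phi(y_0+2j)=\delta_{j,0}$ for $j\in\Z$. Thus $\Phi(S)$ is the indicator function of the event $S>x\sigma$. On the support of $\vartheta$ the function $z/(e^z-1)$ is smooth, uniformly in $\tau$. Differentiating in $y$ and integrating by parts twice in $t$, we find $\|\Phi\|'_w\ll1$. Comparing with the nearest lattice point, we also get $\Phi(y)-\mathbf 1_{y>y_0}\ll w(y)$.

Put $f_0=f*J_{K_0}$. In the Gaussian model, $X$ has mean $\beta-\frac12(f_0(0)+f_0(\frac12))=O(1)$. Since $\widehat J_{K_0}(n)=1+O(n/K_0)$, its variance is
$$s^2=\frac4{\pi^2}\sum_{n\leq K_0}\frac{\sin^2\pi n\beta}n+O(1)=\frac2{\pi^2}\log\bigl(2+K_0\beta(1-\beta)\bigr)+O(1).$$
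Here the terms with $n\leq1/\min(\beta,1-\beta)$ contribute $O(1)$, and the rest are summed by parts, as in \cite[Proposition 4.1]{FR}. So $s^2=\sigma^2+O(\log W)$, and
$$\ww=e^{\tau(\E X-y_0)+\tau^2s^2/2}\,\E(1+|X+\tau s^2-y_0|)^{-2}\ll\frac{e^{-\tau x\sigma+\tau^2s^2/2}}{1+s}\ll W^C\frac{\mathcal G(x)}\sigma.$$
Theorem~\ref{thm:smooth} now gives \eqref{main}: use part i) if $q\leq q_0$ and part ii) otherwise.

For \eqref{cramer}, take $W=W_0$. By part i), both probabilities are equal to $\Prob(X>y_0)+O(\mathcal G(x)/\sigma)$. If $|x|\leq A\sigma$ we may assume that $\sigma$ is large, and then $(y_0-\E X)/s=x+O(1/\sigma)$, which gives the claim. If $|x|>A\sigma$, then $|\tau|\geq1$, so $\mathbf 1_{y>y_0}-\mathbf 1_{x<0}\ll w(y)$. In that case both $\Prob(X>y_0)$ and the Gaussian integral are $\mathbf 1_{x<0}+O(\mathcal G(x)/\sigma)$.
\end{proof}

Integrating \eqref{cramer} against powers of $x$ shows that every moment of $S_\I/\sigma$ is within $O(1/\sigma)$ of the Gaussian moment, for both measures. In particular
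\begin{equation}\label{moments}
\ave{S_\I}=O(1),\qquad\ave{S_\I^2}=\sigma^2+O(\sigma),
\end{equation}
and likewise for Haar measure. So the variance asymptotic of \cite{FR} is included.

\begin{cor}
The estimate \eqref{LLT} holds, with an absolute implied constant.
\end{cor}
\begin{proof}
We may assume that $\sigma$ is large. Under Haar measure $\theta_1,\dots,\theta_g$ form a determinantal process with a projection kernel. Hence $N_\I/2$ is distributed as a sum of independent Bernoulli variables \cite[Theorem 7]{HKPV}. If such a sum has variance $V$, its point probabilities differ by $O(1/V)$ from the Gaussian density with the same mean and variance; see \cite{Pitman}. Together with \eqref{moments}, this gives \eqref{LLT} for Haar measure, without the term $q^{-1/150}$. Now apply \eqref{main} at two consecutive lattice points.
\end{proof}

For $U\in G$, multiply the $2g$ gaps between consecutive angles on $\R/\Z$ by $2g$, and let $\mu_U$ be their empirical distribution. Let $\mu_{\mathrm{GUE}}$ be the GUE spacing distribution, which is continuous and has mean $1$. Put
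$$\operatorname{disc}(U)=\sup_{s\geq0}\bigl|\mu_U[0,s]-\mu_{\mathrm{GUE}}[0,s]\bigr|.$$
Katz and Sarnak \cite[Chapter 1]{KS} proved that $\int\operatorname{disc}\to0$ as $g\to\infty$.

\begin{cor}\label{cor:spacing}
We have $\ave{\operatorname{disc}}\to0$ as $\min(q,g)\to\infty$.
\end{cor}
\begin{proof}
Fix $s>0$. Put $\mathcal E_s(U)=\int\max(t-s,0)\,d\mu_U(t)$, and let $\mathcal E_s^0$ be the same integral for $\mu_{\mathrm{GUE}}$. Both measures have mean $1$, so $|\mathcal E_s-\mathcal E^0_s|\leq s\operatorname{disc}$. Also $\mathcal E_s(U)$ is the measure of the set of $\theta$ for which $(\theta,\theta+s/2g]$ contains no angle. Apart from a set of $\theta$ of measure $O(s/g)$, this event is determined by two counts $N_\I$. So \eqref{TV} with $m=4$ gives
$$\ave{(\mathcal E_s-\mathcal E_s^0)^2}=\int(\mathcal E_s-\mathcal E_s^0)^2+O(q^{-1/150}+s/g)\to0.$$
The function $s\mapsto\mathcal E_s$ is convex, with right derivative $\mu_U[0,s]-1$, and $s\mapsto\mathcal E_s^0$ is differentiable. Hence $\mu_{\Theta_Q}[0,s]\to\mu_{\mathrm{GUE}}[0,s]$ in probability for each $s$. By monotonicity and the continuity of the limit, the convergence is uniform in $s$.
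\end{proof}

Finally we show that the power of $q$ in \eqref{main} cannot be replaced by a quantity that tends to zero as $g\to\infty$.

\begin{prop}\label{prop:sharp}
Let $q$ and $g$ be given. Suppose that the left side of \eqref{main} has absolute value at most $\epsilon\,\mathcal G(x)/\sigma$ for all $\I$ and $x$. Then $\epsilon\gg q^{-1/2}$, with an absolute constant.
\end{prop}
\begin{proof}
Integrating over $x$ gives $\ave{S_\I}-\int S_\I\ll\epsilon$ for every $\beta$. A direct calculation shows that $\pi\int_0^1S_\I\sin\pi\beta\,d\beta=p_1$. Since $\int p_1=0$, we get $\ave{p_1}\ll\epsilon$. If $P$ is a prime of degree one, the sum of $\chi_Q(P)z^{\deg Q}$ over all monic square-free $Q$ is $(1-qz^2)/(1-z^2)$. Hence $\ave{\chi_Q(P)}=-q^{-2g-1}$, and \eqref{explicit} gives $\ave{p_1}=-q^{-1/2}(1-q^{-2g})$.
\end{proof}

\end{document}
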